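\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dv}{\,{\rm dv}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\subjclass[2020]{Primary: 53C25; Secondary: 53E20, 53C24}
\keywords{Ricci soliton, gap theorem, pinched Ricci curvature}

\title[Gap theorems for gradient Ricci solitons]{Gap theorems for Riemannian gradient Ricci solitons with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scalar curvature of a complete non-flat expanding gradient Ricci soliton with nonnegative Ricci curvature cannot decay faster than quadratically in any dimension $n\ge3$. For steady solitons with nonnegative Ricci curvature, we bound the average scalar curvature of balls from below and classify the solitons with faster than linear decay. Neither a K\"ahler structure nor a condition on the full curvature tensor is required. It follows that expanding and steady gradient Ricci solitons with pinched Ricci curvature are Ricci flat for all $n\ge 3$, which settles a problem of Chow, Lu and Ni. We also find the optimal rate at which the pinching may degenerate at infinity.
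\end{abstract}

\maketitle

\section{Introduction}

Expanding and steady Ricci solitons model the long time behavior and the slowly forming singularities of Ricci flow \cite{H}, \cite{Ca2}. A basic question is how fast their curvature can decay. Deng and Zhu proved that a complete non-compact gradient K\"ahler-Ricci soliton with nonnegative Ricci curvature is Ricci flat if the average of its scalar curvature $R$ over balls of radius $r$ is $o(r^{-2})$ in the expanding case, or $o(r^{-1})$ in the steady case \cite{DZ1}. Their proof uses the potential function of the K\"ahler-Ricci flow. For Riemannian expanding solitons, flatness was obtained by Chen and Deruelle when $\Ric\ge0$ and $|\Rm|=o(r^{-2})$ \cite{CD}, and by Chan when $n=3$ and $R=o(r^{-2})$ \cite{Ch1}. In general dimension, Chan gave a lower bound for $R$ of Gaussian type \cite{Ch1}. Here we treat Riemannian solitons of every dimension, with conditions on the Ricci tensor only.

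\begin{defi}
Let $(M^n,g)$ be a connected complete Riemannian manifold of real dimension $n\geq 2$, and let $f$ be a smooth function with
\begin{equation}\label{soliton}
\nabla^2f=\Ric+\frac{\kappa}{2}g.
\end{equation}
We call $(M,g,f)$ an expanding gradient Ricci soliton if $\kappa=1$, and a steady one if $\kappa=0$.
\end{defi}

Suppose that $\Ric\ge0$ and that $g$ is not Ricci flat. Then $R>0$ by the strong maximum principle. We put
$$\Lambda=\sup_MR.$$
If $g$ is expanding, $f$ has a unique critical point $o$, and $R(o)=\Lambda$ \cite{MC}, \cite{DZ1}. If $g$ is steady, we let $o$ be any point, and we always scale $g$ so that the constant $R+|\nabla f|^2$ equals $1$. We write $r(x)=d(o,x)$ and $B_r=B_r(o)$. Recall also that a Ricci flat expanding soliton satisfies $\nabla^2f=\frac12g$, so it is isometric to $\mathbb R^n$ \cite{Ta}.

Our main result is the following.

\begin{theo}\label{main-1}
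Let $(M^n,g,f)$, $n\ge3$, be a complete non-compact gradient Ricci soliton with nonnegative Ricci curvature which is not Ricci flat.

{\rm (i)} If $g$ is expanding, then for every $r>0$,
\begin{equation}\label{pointwise}
\max_{\partial B_r}R\ge\frac{c_0\Lambda}{(r+2\sqrt\Lambda)^2+c_0},\quad\text{where}\quad c_0=\frac{2(n-2)}{\min\{n-1,\,1+2\Lambda\}}.
\end{equation}

{\rm (ii)} If $g$ is steady, then either $\limsup_{x\to\infty}r(x)R(x)\ge\frac12$, or the universal cover of $M$ is the product of the cigar soliton and a Ricci flat manifold.
\end{theo}

In particular, for $n\ge3$, the only expanding soliton with $\Ric\ge0$ and $R=o(r^{-2})$ is $\mathbb R^n$. Cao's expanding solitons satisfy $r^2R\to2(n-2)\Lambda$ (see Section \ref{sec-pinch}). So the order $\Lambda r^{-2}$ in (\ref{pointwise}) is optimal, and $c_0$ is asymptotically sharp as $\Lambda\to0$. Exponential decay does occur if $n=2$, or if $\Ric\ge0$ is weakened to $R\ge0$ (cf. \cite{FIK}, \cite{Ch1}). By examples of Chan and Lee, the maximum in (\ref{pointwise}) cannot be replaced by the minimum \cite{ChL}.

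Splitting results of type (ii) were known for nonnegative sectional curvature \cite{De1}, \cite{CMM}, \cite{MSW}, \cite{DZ2}, and for K\"ahler solitons with nonnegative Ricci curvature and integrable scalar curvature \cite{Ch3}. See \cite{Ch2}, \cite{Hs} for the asymptotic geometry of steady solitons with fast curvature decay. The second alternative in (ii) occurs even for K\"ahler solitons, as the product of the cigar and a flat torus shows. It therefore has to be added to the steady case of Theorem 1.4 in the preprint version of \cite{DZ1}.

Next we consider averages. Set
$$\overline R(r)=\frac{1}{\vol(B_r)}\int_{B_r}R\dv,\qquad q(r)=\sup_{M\setminus B_r}\frac{(2|\Ric|^2-R^2)_+}{R}.$$

\begin{theo}\label{main-2}
Let $(M^n,g,f)$ be a complete non-compact gradient Ricci soliton with nonnegative Ricci curvature which is not Ricci flat.

{\rm (i)} Let $g$ be expanding. Then $\liminf_{r\to\infty}r^2\overline R(r)>0$, provided that
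\begin{equation}\label{dini}
\int_1^\infty\frac{q(r)}{r}\,{\rm d}r<\infty.
\end{equation}
If merely $q(r)\to0$, then $r^{2+\epsilon}\overline R(r)\to\infty$ for every $\epsilon>0$. If $g$ is K\"ahler, then
\begin{equation}\label{exact}
\lim_{r\to\infty}r^2\overline R(r)=2n\Lambda.
\end{equation}

{\rm (ii)} Let $g$ be steady. Then $\liminf_{r\to\infty}r\overline R(r)\ge(\Lambda/4)^n>0$. If $\Lambda=1$, for instance if $f$ has a critical point, then
\begin{equation}\label{sharp-steady}
\liminf_{r\to\infty}r\overline R(r)\ge1.
\end{equation}
\end{theo}

Equality in (\ref{sharp-steady}) holds for the product of the cigar with any compact Ricci flat manifold. If $g$ is K\"ahler or has nonnegative sectional curvature, then $\Ric\le\frac R2g$, and so $q\equiv0$. Thus Theorem \ref{main-2} contains the theorem of Deng and Zhu quoted above. Since $|\Ric|\le R$, condition (\ref{dini}) also holds whenever $R=O((\log r)^{-1-\epsilon})$ for some $\epsilon>0$. We expect that (\ref{dini}) is unnecessary, but we have not been able to remove it. It is not used in any other result of this paper.

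Chow, Lu and Ni asked whether an expanding gradient Ricci soliton of dimension $n\ge3$ can satisfy $\Ric\ge\delta Rg>0$ for a constant $\delta>0$ (Problem 9.62 in \cite{CLN}). This was ruled out by Ma for $n=3$ \cite{Ma}, by Deruelle for $n=4$ \cite{De2}, and by Deng and Zhu in the K\"ahler case \cite{DZ1}. For $n\ge5$ there are results under additional assumptions \cite{Ma}, \cite{De2}, \cite{DSS}. Without the soliton equation, pinching theorems were proved recently for PIC1 pinched manifolds \cite{DLSST} and for K\"ahler manifolds \cite{DJ}. Theorem \ref{main-1} solves the problem in all dimensions, even if $\delta$ is allowed to decay. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\Ric$.

\begin{theo}\label{main-3}
Under the assumptions of Theorem \ref{main-1},
\begin{align*}
\liminf_{x\to\infty}\frac{r^2\lambda_1}{R}&\le2,\quad\text{if $g$ is expanding};\\
\liminf_{x\to\infty}\frac{r\lambda_1}{R}&\le\frac12,\quad\text{if $g$ is steady}.
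\end{align*}
Both constants are attained in every even dimension $n\ge4$.
\end{theo}

\begin{cor}
Let $n\ge3$ and $\delta>0$. A complete non-compact expanding or steady gradient Ricci soliton with $\Ric\ge\delta Rg\ge0$ is Ricci flat. In the expanding case it is isometric to $\mathbb R^n$.
\end{cor}

The comparison of $R$ with $e^{-f}$ goes back to Chow, Lu and Yang \cite{CLY}. Fern\'andez-L\'opez and Garc\'ia-R\'io obtained a sharp lower bound for $R$ on steady solitons by assuming $2|\Ric|^2\le R^2$ \cite{FG}. Our observation is that this inequality comes for free at the points where the maximum principle needs it. If $\nabla(Re^f)=0$ and $\nabla f\ne0$ at a point, then $R/2$ is an eigenvalue of $\Ric$ there. The other eigenvalues are nonnegative and add up to $R/2$, so $2|\Ric|^2\le R^2$.

In Section \ref{sec-max} we turn this observation into a differential inequality. The expanding cases of Theorems \ref{main-1} and \ref{main-2} are proved in Section \ref{sec-exp}, and the steady cases in Section \ref{sec-steady}. Section \ref{sec-pinch} contains the proof of Theorem \ref{main-3}.

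\section{Maximum of scalar curvature on level sets}\label{sec-max}

From now on $M$ is non-compact, $\Ric\ge0$, and $g$ is not Ricci flat. We use the standard consequences of (\ref{soliton}) (cf. \cite{CLN}):
\begin{align}
&\nabla R=-2\Ric(\nabla f),\qquad R+|\nabla f|^2-\kappa f={\rm const},\label{id-1}\\
&\Delta R+\langle\nabla f,\nabla R\rangle+\kappa R+2|\Ric|^2=0,\label{id-2}\\
&\Delta R_{ij}+\nabla_{\nabla f}R_{ij}+\kappa R_{ij}+2R_{iklj}R_{kl}=0.\label{id-3}
\end{align}
Here $R_{ijji}$ is a sectional curvature. Put
$$k=\frac{n-2}{2},\qquad E=Rg-2\Ric,\qquad Q=R^2-2|\Ric|^2.$$
Since ${\rm div}\,E=0$, we have
\begin{equation}\label{id-4}
{\rm div}(E(\nabla f))=\langle E,\nabla^2f\rangle=Q+\kappa kR.
\end{equation}

In this section we assume that
\begin{equation}\label{A}
\text{the critical set of $f$ is non-empty and compact.}
\end{equation}
This is automatic for expanding solitons, where $\nabla^2f\ge\frac12g$. As $f$ is convex, its critical points are its minimum points. We take $o$ to be one of them and normalize $f(o)=0$. By convexity and (\ref{A}), $f\ge cr$ outside a compact set for some $c>0$. Hence $f$ is proper, and $\Sigma_s=\{f=s\}$ is a smooth compact hypersurface for each $s>0$, with unit normal $\nu=\nabla f/|\nabla f|$.

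By (\ref{id-1}), $R$ is nondecreasing along the integral curves of $-\nabla f$. These curves accumulate on the critical set, where $R$ is constant. Therefore $R(o)=\Lambda$ and
\begin{equation}\label{id-5}
R+|\nabla f|^2=\Lambda+\kappa f.
\end{equation}
Define
$$\mu(s)=\max_{\Sigma_s}R,\qquad P(s)=\Lambda+\kappa s-\mu(s)=\min_{\Sigma_s}|\nabla f|^2>0.$$
Then $\mu(s)\to\Lambda$ as $s\to0$. If $\Psi_t$ is the flow of $\nabla f/|\nabla f|^2$, then $\mu(s)=\max_{x\in\Sigma_1}R(\Psi_{s-1}(x))$. So on each compact subinterval of $(0,\infty)$, the function $\mu+Cs^2$ is convex for some $C$. We denote by $\mu'$ the right derivative, which is right continuous, and we set
$$w=\mu+\mu'.$$

Call a function $h$ \emph{admissible} if, on each compact subinterval of its domain, $h+Cs$ is nondecreasing for some $C$. Locally Lipschitz functions are admissible, and so is $w$. This class is preserved by sums, by multiplication with nonnegative locally Lipschitz functions, and by composition on the left with smooth increasing functions. An admissible function with $h'\ge0$ almost everywhere is nondecreasing.

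\begin{lem}\label{ode}
We have $|w|\le\mu$ on $(0,\infty)$. Moreover, almost everywhere,
\begin{equation}\label{ode-1}
Pw'\ge-\Big(\mu+w+\frac{\kappa n}{2}\Big)w+\kappa k\mu
\end{equation}
and
\begin{equation}\label{ode-2}
-\mu'\ge2\mu\min_{\Sigma_s}\frac{\lambda_1}{R}.
\end{equation}
\end{lem}

\begin{proof}
For almost every $s$, the function $\mu'$ is differentiable at $s$, and then $\mu$ has a second order Taylor expansion at $s$. Fix such an $s$, and choose $x\in\Sigma_s$ with $R(x)=\mu(s)$. Since $R\le\mu\circ f$ with equality at $x$, we have at $x$,
\begin{equation}\label{touch}
\nabla R=\mu'\nabla f,\qquad \Delta R\le\mu''P+\mu'\Big(\mu+\frac{\kappa n}2\Big).
\end{equation}
By (\ref{id-1}), $\nu$ is an eigenvector of $\Ric$ with eigenvalue
$$a=-\frac{\mu'}2=\frac{\mu-w}2.$$
This gives (\ref{ode-2}). The remaining eigenvalues are nonnegative, and their sum is $b=\frac{\mu+w}2$. From $a,b\ge0$ we get $|w|\le\mu$, which extends to all $s$ by right continuity. Furthermore,
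$$2|\Ric|^2\le2a^2+2b^2=\mu^2+w^2.$$
Inserting this and (\ref{touch}) into (\ref{id-2}), we obtain
$$0\le P(\mu''+\mu')+(w-\mu)\Big(\mu+\frac{\kappa n}{2}\Big)+\kappa\mu+\mu^2+w^2,$$
which is (\ref{ode-1}).
\end{proof}

To determine the sign of $w$, we need some information at the critical set.

\begin{lem}\label{rank}
If $g$ is steady, then $\Ric$ has rank at least two at each critical point of $f$.
\end{lem}

\begin{proof}
At a critical point $x$ we have $R=1$. Suppose that $\Ric(x)=e\otimes e$ for a unit vector $e$. Extend $e$ by parallel transport along the geodesics from $x$. The function $R-\Ric(e,e)$ is nonnegative and vanishes at $x$. But at $x$, (\ref{id-2}) gives $\Delta R=-2$, and (\ref{id-3}) gives $(\Delta\Ric)(e,e)=-2\Rm(e,e,e,e)=0$. So this function has negative Laplacian at a minimum point, which is impossible.
\end{proof}

\begin{lem}\label{positive}
We have $w\ge0$ on $(0,\infty)$. If $w(s_1)>0$, then $w>0$ on $[s_1,\infty)$.
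\end{lem}

\begin{proof}
Let
$$I(s)=\exp\int_1^s\frac{\mu+w+\kappa n/2}{P}\,{\rm d}\sigma.$$
By Lemma \ref{ode}, both $I$ and $Iw$ are nondecreasing. This proves the second assertion.

Suppose that $w(s_1)=-\delta<0$. Then $w\le-\delta$ on $(0,s_1]$. As $(e^s\mu)'=e^sw$, it follows that
\begin{equation}\label{decrease}
Re^f\le\Lambda-\delta f\quad\text{on }\{f\le s_1\}.
\end{equation}
On the other hand, $\Ric(o)$ has an eigenvalue $\lambda$ with
$$2\lambda\le\Lambda\quad\text{and}\quad2\lambda+\kappa>0.$$
Indeed, we take the least eigenvalue if $\kappa=1$. If $\kappa=0$, we take the least positive one and use Lemma \ref{rank}. Along the unit speed geodesic from $o$ in a corresponding eigendirection,
$$f=\frac{2\lambda+\kappa}{4}t^2+o(t^2),\qquad|\nabla f|^2=\frac{(2\lambda+\kappa)^2}{4}t^2+o(t^2).$$
By (\ref{id-5}), $R=\Lambda-2\lambda f+o(f)$ there. Hence $Re^f=\Lambda+(\Lambda-2\lambda)f+o(f)$, which contradicts (\ref{decrease}).
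\end{proof}

\section{Expanding Ricci solitons}\label{sec-exp}

For an expanding soliton we have $\nabla^2f\ge\frac12g$, and $f\le|\nabla f|^2\le f+\Lambda$ by (\ref{id-5}). Integration along minimal geodesics from $o$ gives
\begin{equation}\label{f-growth}
\frac{r^2}4\le f\le\Big(\frac r2+\sqrt\Lambda\Big)^2-\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-1} (the expanding case)]
By Lemmas \ref{ode} and \ref{positive}, $0\le w\le\mu$. Put $A=\mu-w=-\mu'\ge0$. Then $P'=1+A$, and (\ref{ode-1}) can be rewritten as
$$Pw'\ge-w(1+2w)+A(k-w).$$
Hence, almost everywhere,
\begin{equation}\label{key}
\Big(\frac{Pw}{1+2w}\Big)'=\frac{Pw'+(1+A)w(1+2w)}{(1+2w)^2}\ge-\mu'\,\frac{k+2w^2}{(1+2w)^2}.
\end{equation}
The Cauchy-Schwarz inequality gives $(1+2w)^2\le(k+2w^2)(\frac1k+2)$. Since $1+2k=n-1$ and $w\le\mu$, we get
$$\frac{k+2w^2}{(1+2w)^2}\ge\max\Big\{\frac{k}{n-1},\frac{k}{(1+2\mu)^2}\Big\}.$$
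Let $G(\tau)$ be either of the functions $\frac{k\tau}{n-1}$ and $\frac{k\tau}{1+2\tau}$. By (\ref{key}), the admissible function
$$\frac{Pw}{1+2w}+G(\mu)$$
is nondecreasing. It tends to $G(\Lambda)$ as $s\to0$. Therefore
$$\frac{P\mu}{1+2\mu}\ge\frac{Pw}{1+2w}\ge\max\Big\{\frac{k(\Lambda-\mu)}{n-1},\frac{k(\Lambda-\mu)}{(1+2\Lambda)(1+2\mu)}\Big\}.$$
Thus $P\mu\ge\frac{c_0}4(\Lambda-\mu)$. As $P\le s+\Lambda$, we arrive at
\begin{equation}\label{mu-lower}
\mu(s)\ge\frac{c_0\Lambda}{4(s+\Lambda)+c_0},\quad\forall~s>0.
\end{equation}

Given $r>0$, define $s$ by $4(s+\Lambda)=(r+2\sqrt\Lambda)^2$, and choose $x\in\Sigma_s$ with $R(x)=\mu(s)$. By (\ref{f-growth}), $r(x)\ge r$. The integral curve of $-\nabla f$ from $x$ converges to $o$, so it meets $\partial B_r$. Since $R$ is nondecreasing along this curve, $\max_{\partial B_r}R\ge\mu(s)$. This proves (\ref{pointwise}).
\end{proof}

We turn to averages. Let
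$$V(s)=\vol\{f\le s\},\qquad\chi(s)=\int_{\{f\le s\}}R\dv.$$
The next lemma is valid for $\kappa=0$ as well. Its first formula is a special case of the Duistermaat-Heckman theorem \cite{DH}, and we include a direct proof.

\begin{lem}\label{kahler}
Suppose that (\ref{A}) holds, $g$ is K\"ahler, and $M$ is diffeomorphic to $\mathbb R^{2m}$. Then
$$V(s)=V(1)s^m\quad\text{and}\quad\chi+\chi'=\Lambda V'.$$
\end{lem}

\begin{proof}
Let $\omega=g(J\cdot,\cdot)$ and $\xi=J\nabla f$. Then $\xi$ is a Killing field which vanishes at $o$, and $\iota_\xi\omega=-df$. The closure of its flow is a compact group of isometries preserving $\omega$. By averaging a primitive of $\omega$ over this group, we find a $1$-form $\theta$ with $d\theta=\omega$ and $L_\xi\theta=0$. Cartan's formula gives $d(\theta(\xi))=df$, so $\theta(\xi)=f$.

Define $Z$ by $\iota_Z\omega=\theta$. Then $L_Z\omega=\omega$, so ${\rm div}\,Z=m$. Also $Zf=\omega(Z,\xi)=f$. The divergence theorem and the co-area formula yield $mV=sV'$, which is the first formula. By (\ref{id-5}),
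$$\chi+\kappa mV=\int_{\{f\le s\}}\Delta f\dv=\int_{\Sigma_s}|\nabla f|=(\Lambda+\kappa s)V'-\chi'.$$
The second formula follows.
\end{proof}

In the Riemannian case we use the flux of the Einstein tensor. Integral identities for this tensor were applied in \cite{CMM} to solitons with nonnegative sectional curvature. By (\ref{id-4}),
\begin{equation}\label{flux}
\Phi(s):=\int_{\Sigma_s}E(\nabla f,\nu)=\int_{\{f\le s\}}(Q+kR)\dv.
\end{equation}
Put $Y(s)=\int_{\Sigma_s}R|\nabla f|$. Since $E\le Rg$ and $\chi'=\int_{\Sigma_s}R/|\nabla f|$, we have
\begin{equation}\label{compare}
\Phi\le Y,\qquad s\chi'\le Y\le(s+\Lambda)\chi'.
\end{equation}
The integrand in (\ref{flux}) has no evident sign. Theorem \ref{main-1} provides a substitute.

\begin{lem}\label{flux-positive}
If $g$ is expanding and $n\ge3$, then $\Phi(s)>0$ for some arbitrarily large $s$.
\end{lem}

\begin{proof}
Suppose that $\Phi(s)\le0$ for all large $s$. We have $Y=\int_{\{f\le s\}}{\rm div}(R\nabla f)\dv$ and
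$${\rm div}(R\nabla f)=E(\nabla f,\nabla f)-R|\nabla f|^2+R\Big(R+\frac n2\Big).$$
So by (\ref{compare}), for large $s$,
$$Y'\le\Phi-Y+\Big(\Lambda+\frac n2\Big)\chi'\le-\frac34Y.$$
Hence $\chi'=O(e^{-3s/4})$, and the function $u=Re^{f/2}$ is integrable on $M$. By (\ref{id-2}),
$$\Delta u=e^{f/2}\Big(-R-2|\Ric|^2+\frac R2\Delta f+\frac R4|\nabla f|^2\Big)\ge\Big(\frac f4-1-2\Lambda\Big)u.$$
Thus $u$ is subharmonic outside a compact set.

When $\Ric\ge0$, the value of a nonnegative subharmonic function at the center of a ball is at most $C(n)$ times its average over the ball \cite{LS}. We apply this to $B_{r(x)/2}(x)$ for large $r(x)$. By volume comparison, this ball has volume at least $4^{-n}\vol(B_1)$. It follows that $u$ is bounded. Then $\mu(s)\le Ce^{-s/2}$, which contradicts (\ref{mu-lower}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2} (the expanding case)]
\textbf{K\"ahler solitons:} The function $f$ is a proper Morse function whose only critical point is a minimum. So $M$ is diffeomorphic to $\mathbb R^n$, and Lemma \ref{kahler} applies with $n=2m$. It gives
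$$\chi(s)=\Lambda\int_0^se^{\sigma-s}V'(\sigma)\,{\rm d}\sigma=(1+o(1))\,m\Lambda V(1)s^{m-1}.$$
By (\ref{f-growth}), $B_r$ lies between two sublevel sets of $f$ with $s=(1+o(1))r^2/4$. Hence $r^2\overline R(r)\to4m\Lambda$, which is (\ref{exact}). This also covers the case $n=2$.

\textbf{Riemannian solitons:} Let $n\ge3$ and $q(r)\to0$. The latter follows from (\ref{dini}), since $q$ is nonincreasing. For large $s$ we have $r\ge\sqrt s$ on $\Sigma_s$, and $q(\sqrt s)<k$. Then (\ref{flux}) and (\ref{compare}) imply
$$\Phi'\ge(k-q(\sqrt s))\chi'\ge\frac{k-q(\sqrt s)}{s+\Lambda}\,\Phi.$$
We integrate from a large value of $s$ at which $\Phi>0$, given by Lemma \ref{flux-positive}. For some $c>0$ and all large $s$, we obtain
$$\Phi(s)\ge cs^k\exp\Big(-2\int_1^{\sqrt s}\frac{q(t)}t\,{\rm d}t\Big).$$
Moreover $\Phi\le(\Lambda+k)\chi$ by (\ref{flux}), and $\chi(r^2/4)\le\int_{B_r}R\dv$ by (\ref{f-growth}). Since $\vol(B_r)\le C(n)r^n$, there is $c'>0$ such that for large $r$,
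$$r^2\overline R(r)\ge c'\exp\Big(-2\int_1^r\frac{q(t)}t\,{\rm d}t\Big).$$
Both remaining assertions follow from this inequality.
\end{proof}

\section{Steady Ricci solitons}\label{sec-steady}

In this section $\kappa=0$ and $R+|\nabla f|^2=1$. We begin with the estimate of averages, for which no critical point is needed.

\begin{proof}[Proof of Theorem \ref{main-2} (the steady case)]
By volume comparison, the quantity $\liminf_{r\to\infty}r\overline R(r)$ does not depend on the center $o$. Fix any $o$, normalize $f(o)=0$, and put
$$\alpha=|\nabla f|(o)=\sqrt{1-R(o)}<1,\qquad d=d(o,\cdot).$$
Since $f$ is convex and $|\nabla f|\le1$, we have
\begin{equation}\label{convex}
-\alpha d\le f\le d,\qquad\langle\nabla f,\nabla d\rangle\ge-\alpha\quad\text{a.e.}
\end{equation}

We test the equation $\Delta f=R$ with $\psi=((1-\alpha)r-d-f)_+$. By (\ref{convex}), $\psi\le(1-\alpha)(r-d)_+$, and $\psi>0$ on $B_{(1-\alpha)r/2}$. Hence
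\begin{align*}
(1-\alpha)r\int_{B_r}R\dv\ge\int_M\psi R\dv&=\int_{\{\psi>0\}}\big(1-R+\langle\nabla f,\nabla d\rangle\big)\dv\\
&\ge(1-\alpha)\vol(B_{(1-\alpha)r/2})-\int_{B_r}R\dv.
\end{align*}
Volume comparison now gives
$$\liminf_{r\to\infty}r\overline R(r)\ge\Big(\frac{1-\alpha}2\Big)^n\ge\Big(\frac{R(o)}4\Big)^n.$$
Taking the supremum over $o$, we get the first assertion.

For the second one we use the test function $(r-f)\zeta$, where $\zeta=\min\{1,(r-d)_+/\delta\}$ and $0<\delta<r$. On $B_r$ we have $0\le r-f\le(1+\alpha)r$. Also $\vol(B_r\setminus B_{r-\delta})\le\frac{n\delta}r\vol(B_r)$ by volume comparison. Thus
\begin{align*}
(1+\alpha)r\int_{B_r}R\dv&\ge\int_M\zeta(1-R)\dv+\frac1\delta\int_{B_r\setminus B_{r-\delta}}(r-f)\langle\nabla f,\nabla d\rangle\dv\\
&\ge\int_M\zeta(1-R)\dv-2n\alpha\,\vol(B_r).
\end{align*}
Letting $\delta\to0$, we find
$$\overline R(r)\ge\frac{1-2n\alpha}{1+(1+\alpha)r},\quad\forall~r>0.$$
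If $\Lambda=1$, we can choose $o$ with $\alpha$ arbitrarily small, and (\ref{sharp-steady}) follows.
\end{proof}

In our normalization the cigar is $dr^2+4\tanh^2(r/2)d\vartheta^2$. It has $\int R\dv=4\pi$ and $\vol(B_r)=4\pi r+O(1)$. So $r\overline R(r)\to1$ on the cigar and on its products with compact Ricci flat manifolds.

\begin{lem}\label{linear}
If $R\to0$ at infinity, then (\ref{A}) holds and $f/r\to1$ at infinity.
\end{lem}

\begin{proof}
The integral curve of $-\nabla f$ from a point $x$ stays in the compact set $\{R\ge R(x)\}$. So it accumulates at a critical point. The critical set is $\{R=1\}$, which is compact. Hence (\ref{A}) holds, and we normalize $f$ as in Section \ref{sec-max}. Clearly $f\le r$. Given $\epsilon\in(0,1)$, we have $|\nabla f|\ge1-\epsilon$ outside a compact set $\{f\le s_\epsilon\}$. Following $-\nabla f$ down to this set, we get $r\le f/(1-\epsilon)+C_\epsilon$.
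\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1} (the steady case)]
Assume that $\limsup_{x\to\infty}rR<\frac12$. By Lemma \ref{linear}, the results of Section \ref{sec-max} apply with $\Lambda=1$. Moreover $P\to1$, and there is $\beta<1$ such that $2\mu/P\le\beta/s$ for large $s$.

\textbf{Step 1: $R=e^{-f}$.} Since $0\le w\le\mu$, (\ref{ode-1}) gives $w'\ge-\beta w/s$ for almost every large $s$. So $s^\beta w$ is eventually nondecreasing. But $s^\beta w\le s^\beta\mu\to0$. Thus $w=0$ for large $s$, and $w\equiv0$ by Lemma \ref{positive}. This means that $\mu=e^{-s}$. In other words, $v=Re^f$ is at most $1$, and it equals $1$ somewhere on each $\Sigma_s$.

We claim that for every unit vector $e$,
\begin{equation}\label{algebra}
Q\ge-|E(e)|^2.
\end{equation}
If $\lambda_n\le R/2$, then $Q\ge0$. Otherwise let $\eta=2\lambda_n-R>0$. Then
$$2|\Ric|^2\le2\lambda_n^2+2(R-\lambda_n)^2=R^2+\eta^2.$$
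The eigenvalues of $E$ are $-\eta$ and $R-2\lambda_j\ge R-2(R-\lambda_n)=\eta$ for $j<n$. So $|E(e)|\ge\eta$, and (\ref{algebra}) follows.

By (\ref{id-1}), $\nabla v=e^fE(\nabla f)$. Hence (\ref{id-4}) and (\ref{algebra}) give, on $U=\{f>0\}$,
\begin{equation}\label{v-equation}
\Delta v-\langle\nabla f,\nabla v\rangle=e^fQ\ge-\frac{e^{-f}}{|\nabla f|^2}|\nabla v|^2.
\end{equation}
By Lemma \ref{rank} and the implicit function theorem, the closed set $M\setminus U=\{\nabla f=0\}$ is locally contained in submanifolds of codimension two. So $U$ is connected and dense. The strong maximum principle yields $v\equiv1$.

\textbf{Step 2: Splitting.} We now have $E(\nabla f)=0$, and $Q=0$ by (\ref{v-equation}). On $U$, therefore, $\Ric(\nu)=\frac R2\nu$. The other eigenvalues are nonnegative, their sum is $R/2$, and the sum of their squares is $R^2/4$. Consequently the smooth tensor
$$\Pi=\frac2R\Ric$$
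is, on $U$, the orthogonal projection onto a plane field $D$ containing $\nu$. Let $\{\nu,e\}$ be an orthonormal basis of $D$, and let $K$ be the sectional curvature of $D$. Differentiating $\Pi^2=\Pi$, we see that $\nabla_X\Pi$ maps $D$ into $D^\perp$ and $D^\perp$ into $D$. So the Ricci identity for $\nabla f$ gives
\begin{align*}
K|\nabla f|^2&=(\nabla_e\Ric)(\nabla f,e)-(\nabla_{\nabla f}\Ric)(e,e)\\
&=-\frac12\langle\nabla R,\nabla f\rangle=\frac R2|\nabla f|^2.
\end{align*}
Thus $K=R/2$.

Next we pair (\ref{id-3}) with $\Pi^\perp=g-\Pi$. We have
$$\langle\Pi,\Pi^\perp\rangle=\langle\nabla_X\Pi,\Pi^\perp\rangle=0,\qquad\langle\Delta\Pi,\Pi^\perp\rangle=|\nabla\Pi|^2,$$
and
$$R_{iklj}\Pi_{kl}\Pi^\perp_{ij}=\langle\Ric,\Pi\rangle-2K=R-2K=0.$$
It follows that $\frac R2|\nabla\Pi|^2=0$ on $U$. So $\Pi$ is a parallel projection of rank two on $M$. By de Rham's theorem, the universal cover is a product $S\times N$, where $S$ is tangent to $D$ and $N$ is Ricci flat. Since $\nabla f\in D$, the surface $S$ is a complete steady gradient soliton whose curvature is positive and attains its maximum. Such a surface is the cigar (cf. \cite{H}, \cite{CLN}).
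\end{proof}

\section{Pinched Ricci curvature}\label{sec-pinch}

\begin{proof}[Proof of Theorem \ref{main-3}]
\textbf{The expanding case:} If the inequality fails, there is $\beta>1$ such that $2\lambda_1/R\ge4\beta/r^2\ge\beta/f$ outside a compact set. Here we used (\ref{f-growth}). By (\ref{ode-2}), $\mu'\le-\beta\mu/s$ for almost every large $s$. So $\mu=O(s^{-\beta})$, which contradicts (\ref{mu-lower}).

\textbf{The steady case:} Suppose that for some $\beta>1$,
\begin{equation}\label{pinch}
2\lambda_1\ge\frac{\beta R}{r}>0\quad\text{outside a compact set.}
\end{equation}
We first verify (\ref{A}). Assume that $f$ has no critical point. Then the integral curve of $-\nabla f$ from $o$ has no accumulation point. So it leaves every compact set, and it has infinite length. Along this curve $R\ge R(o)$, and $r$ is at most the arc length $\sigma$. Thus for large $\sigma$,
$$\frac{{\rm d}}{{\rm d}\sigma}|\nabla f|=-\Ric(\nu,\nu)\le-\frac{R(o)}{2\sigma}.$$
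This would make $|\nabla f|$ negative. Hence $f$ has a critical point. The convex function $f$ is constant on a geodesic $\gamma$ joining two critical points, so $\Ric(\gamma',\gamma')=0$. By (\ref{pinch}), the critical set is therefore compact.

Now Section \ref{sec-max} applies, and $f\ge cr$ outside a compact set. By (\ref{ode-2}) and (\ref{pinch}), $\mu'\le-c\mu/s$ for almost every large $s$. So $R\to0$, and Lemma \ref{linear} gives $f/r\to1$. Using (\ref{ode-2}) and (\ref{pinch}) once more, we get $\mu=O(s^{-\beta'})$ for any $\beta'\in(1,\beta)$. Hence $rR\to0$. By Theorem \ref{main-1}, the universal cover has a Ricci flat factor of dimension $n-2\ge1$. Then $\lambda_1\equiv0$, contrary to (\ref{pinch}).

\textbf{Sharpness:} Let $n=2m\ge4$. Cao constructed $U(m)$-invariant gradient K\"ahler-Ricci solitons with positive curvature on $\mathbb C^m$. There is a steady one \cite{Ca1}, and there is a one-parameter family of expanding ones which degenerates to the flat metric \cite{Ca2}. On each of them $R=\mu(f)$, so $\chi'=\mu V'$. Lemma \ref{kahler} gives
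$$(s^{m-1}\mu)'+s^{m-1}\mu=(m-1)\Lambda s^{m-2}.$$
Hence
$$\mu(s)=(m-1)\Lambda\int_0^1(1-\tau)^{m-2}e^{-s\tau}\,{\rm d}\tau.$$
As $s\to\infty$, both $s\mu$ and $-s^2\mu'$ tend to $(m-1)\Lambda$. The Ricci eigenvalues are $-\mu'/2$ on the span of $\nu$ and $J\nu$, and $(\mu+\mu')/(2m-2)$ on its orthogonal complement. Therefore $f\lambda_1/R\to\frac12$.

In the steady case $f/r\to1$, so $r\lambda_1/R\to\frac12$. In the expanding case $f/r^2\to\frac14$, so $r^2\lambda_1/R\to2$. In the latter case we also obtain $r^2R\to2(n-2)\Lambda$, as stated in the introduction.
\end{proof}

\end{document}
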